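# Subadditivity of adjoints of ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the excellent regular local rings in which adjoints of ideals are subadditive: they are those of dimension at most three and those of residue characteristic zero. We construct a counterexample in every regular local ring of dimension at least four and positive residue characteristic. The construction also disproves Lipman's conjecture on adjoints of powers and his vanishing conjecture. In all dimensions we prove subadditivity for two ideals that are monomial in possibly different generalized regular systems of parameters.

&nbsp;

Lipman [14] defined a version of the multiplier ideal that needs neither a base field nor resolution of singularities. A *prime divisor* of a regular domain $R$ is a valuation $v$ of its field of fractions whose valuation ring $R_v$ is a discrete valuation ring essentially of finite type over $R$. If $v$ has value group $\mathbb Z$, we put $A_R(v)=v(J_{R_v/R})+1$, where $J_{R_v/R}$ is the Jacobian ideal. We also admit positive rational multiples of $v$, with $A_R(\lambda v)=\lambda A_R(v)$.

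**Definition 0.1:** *The **adjoint** of a non-zero ideal $I$ of $R$ is*
$$\operatorname{adj}(I)=\{g\in R \mid v(g)+A_R(v)>v(I)\text{ for all prime divisors } v \text{ of } R\}.$$
*Adjoints are **subadditive** in $R$ if $\operatorname{adj}(IJ)\subseteq \operatorname{adj}(I)\operatorname{adj}(J)$ for all non-zero ideals $I,J$.*

Demailly, Ein and Lazarsfeld [6] proved subadditivity for smooth complex varieties, and Jonsson and Mustață [12] extended it to excellent regular $\mathbb Q$-algebras. It holds in dimension two by Takagi and Watanabe [20]. Hübl and Swanson [9] gave another proof in dimension two, treated ideals generated by monomials in one generalized regular system of parameters, and left the general case open. Test ideals [8] and their perfectoid analogues [16] are subadditive, but they can be smaller than adjoints.

Our main result, Theorem 4.2, settles the question: *adjoints are subadditive in an excellent regular local ring $R$ if and only if $\dim R\le 3$ or $R$ contains $\mathbb Q$.* The counterexamples do not need excellence, and they exist in equal and mixed characteristic, ramified or not. One of the two ideals is $(s,t)^2$, for two regular parameters $s,t$.

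Two conjectures from [14] are closely related. Conjecture (1.6) says that $\operatorname{adj}(I^{n+1})=I\operatorname{adj}(I^n)$ for $n\ge \ell-1$, where $\ell$ is the analytic spread of $I$. The vanishing conjecture (2.2) says that $H^i(Y,I\omega_Y)=0$ for $i>0$ whenever $Y$ is obtained from $\operatorname{Spec}R$ by blowing up regular centers and $I\mathcal O_Y$ is invertible. Both are proved in [14] and Cutkosky's appendix to it in dimension two and for varieties in characteristic zero. Ajit [2] obtained the vanishing in dimension three, and Ishii [10] obtained it for certain finitely supported ideals. We show that both conjectures fail in dimension four, in every positive characteristic.

Section 1 contains the estimates for $A_R(v)$ that we need. In Section 2 we deduce subadditivity from vanishing, which gives the positive results. In Section 3 we study an inseparable hypersurface, and in Section 4 we build the counterexamples from it.

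## 1. Estimates for prime divisors

We use the following standard facts.

**(a)** If $R\subseteq R'\subseteq R_v$ with $R'$ regular and essentially of finite type over $R$, then $A_R(v)=A_{R'}(v)+v(J_{R'/R})$ [15, p. 201]. If $R'$ is a local quadratic transform of $(R,\mathfrak m)$ with $\mathfrak mR'=eR'$, then $J_{R'/R}=e^{\dim R-1}R'$.

**(b)** If $R$ is local and $y_1,\dots,y_l$ is part of a regular system of parameters, then $A_R(v)\ge v(y_1\cdots y_l)$. Equality holds if $v$ is monomial in the $y_i$ [9, Lemmas 1.2 and 3.4].

**(c)** The local quadratic transforms along a prime divisor $v$, starting at its center, reach $R_v$ in finitely many steps [1, Proposition 3].

**(d)** For rational $N>0$, the *Gauss extension* $\sum a_jT^j\mapsto\min_j(v(a_j)+jN)$ is a prime divisor of $R[T]$ on which $A_{R[T]}$ equals $A_R(v)+N$. This follows from (a) and (b), applied to $R_v[T]$.

**(e)** Suppose that a polynomial over a regular ring has total degree $m$ in some of its variables, and that a monomial of degree $m$ in those variables has a unit coefficient. Then the polynomial has order at most $m$ at every prime ideal, because one of its Hasse derivatives of order $m$ is a unit.

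**Lemma 1.1:** *Let $v$ be a prime divisor of a regular domain $R$. If $g\in R$ has order at most $m$ at the center of $v$, then $v(g)\le mA_R(v)$.*

*Proof:* Localize at the center and use induction on the number of steps in (c). The case $R=R_v$ is clear. Otherwise $\dim R\ge2$. Let $R'$ be the first quadratic transform, with $\mathfrak mR'=eR'$, and write $g=e^\mu g'$, where $\mu\le m$ is the order of $g$. Modulo $e$, the element $g'$ is a non-zero polynomial of degree at most $\mu$ over $R/\mathfrak m$. So $g'$ has order at most $m$ in $R'$, and $v(g)\le mv(e)+mA_{R'}(v)\le mA_R(v)$. ∎

A weighted version follows by the familiar passage to an extended Rees algebra.

**Lemma 1.2:** *Let $R$ be regular local, $y_1,\dots,y_l$ part of a regular system of parameters, and $v$ a prime divisor. Let $b_1,\dots,b_l,\beta$ be rational numbers with $0<b_i\le v(y_i)$. Let $g=\sum c_\alpha y^\alpha$ be a finite sum with $c_\alpha\in R$ and $\sum_i\alpha_ib_i\ge\beta$ for all $\alpha$. Suppose that*
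$$g^*=\sum_{\sum\alpha_ib_i=\beta}c_\alpha Y^\alpha\in (R/(y_1,\dots,y_l))[Y_1,\dots,Y_l]$$
*has order at most $m$ at every prime ideal, where $m\geq 1$. Then*
$$A_R(v)\ge b_1+\dots+b_l+\frac{v(g)-\beta}{m}.$$

*Proof:* Let $N$ be a positive integer such that $N\beta$ and all $Nb_i$ are integers. Let $v'$ be the Gauss extension of $Nv$ with $v'(T)=1$. It is non-negative on
$$R'=R[T,Y_1,\dots,Y_l]/(y_i-T^{Nb_i}Y_i\mid 1\le i\le l).$$
As the $y_i$ form a regular sequence, $T$ is a non-zerodivisor on $R'$. We have $R'[1/T]=R[T,1/T]$ and $R'/(T)=(R/(y_1,\dots,y_l))[Y_1,\dots,Y_l]$. So $R'$ is a regular domain, and its Jacobian ideal over $R[T]$ is generated by $T^{N\sum b_i}$. By (a) and (d),
$$A_{R'}(v')=NA_R(v)+1-N\textstyle\sum b_i.$$
Write $g=T^{N\beta}g'$, so that $g'\equiv g^*$ modulo $T$. The center of $v'$ contains $T$, hence $g'$ has order at most $m$ there. Lemma 1.1 gives $N(v(g)-\beta)\le mA_{R'}(v')$. Divide by $N$ and let $N$ tend to infinity. ∎

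The next lemma replaces the Gauss extension when a quotient map has no section.

**Lemma 1.3:** *Let $R$ be regular local, $z_1,\dots,z_r$ part of a regular system of parameters, and $S=R/(z_1,\dots,z_r)$. Let $v$ be a prime divisor of $S$, and let $g_1,\dots,g_j\in R$ have non-zero images $\bar g_i$ in $S$. For every sufficiently large rational $N$ there is a prime divisor $v_N$ of $R$ such that:*

1. *$v_N(z_i)=N$ for all $i$, and $A_R(v_N)=A_S(v)+rN$;*
2. *$v_N(G)\le v(\bar G)$ for all $G\in R$, with equality for $G=g_1,\dots,g_j$.*

*Proof:* We may assume that $v$ has value group $\mathbb Z$. Let $S_0\subset\dots\subset S_l=S_v$ be the sequence in (c), and let $R_0$ be the localization of $R$ at the preimage of the center of $v$. We lift the sequence step by step.

Suppose that $S_i=R_i/(z^{(i)})$, where the $r$-tuple $z^{(i)}$ is part of a regular system of parameters of $(R_i,\mathfrak m_i)$. Choose $e_i\in\mathfrak m_i$ whose image generates $\mathfrak m_iS_{i+1}$, and put $z^{(i+1)}=z^{(i)}/e_i$. Then $R_i[\mathfrak m_i/e_i]$ has a local ring $R_{i+1}$ with $R_{i+1}/(z^{(i+1)})=S_{i+1}$.

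Now $R_l$ has a regular system of parameters $\pi,z^{(l)}$, where $\bar\pi$ is a uniformizer of $S_v$. Let $v_N$ be the monomial valuation with value $1$ on $\pi$ and value $N'=N-\sum v(\bar e_i)$ on each entry of $z^{(l)}$. For every $a$, the ideal $\{v_N\ge a\}$ of $R_l$ is generated by monomials, so it maps into $\{v\ge a\}$. Thus $v_N(G)\le v(\bar G)$.

If $v(\bar G)=a<N'$, then $G$ is a unit times $\pi^a$ plus an element of $(z^{(l)})$, so $v_N(G)=a$. For large $N$ this applies to all $g_i$ and $e_i$. Hence $v_N(z_i)=N$, and by (a) and (b),
$$A_R(v_N)=1+rN'+\sum_{i<l}(\dim S_i+r-1)\,v(\bar e_i)=A_S(v)+rN. \qquad ∎$$

## 2. Vanishing and subadditivity

Let $R$ be a regular domain with field of fractions $K$, and let $\varphi:Y\to\operatorname{Spec}R$ be projective and birational with $Y$ normal. The complex $\varphi^!R$ has no cohomology in negative degrees. Its cohomology in degree zero, viewed in $K$ through the generic point, is the inverse $\omega_Y$ of the Jacobian ideal [15, (2.3)]. If $I\mathcal O_Y$ is invertible, then $\operatorname{adj}(I)\subseteq H^0(Y,I\omega_Y)$, with equality when $Y$ is regular [14, (1.3) and (1.3.1)].

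**Definition 2.1:** *A **principalization** of a non-zero ideal $I$ is a composite $Y\to\operatorname{Spec}R$ of blow-ups with regular centers such that $I\mathcal O_Y$ is invertible. The ideal $I$ has the **vanishing property** if it has a principalization $Y$ with $H^i(Y,I\omega_Y)=0$ for all $i>0$.*

Vanishing also drives the proofs of subadditivity in characteristic zero. The one closest to ours is the homological proof of Iyengar, Ma, Schwede and Walker [11, Theorem 4.3]. The argument below uses no fractional exponents, which turns out to be essential, and it needs no principalization of $IJ$.

**Theorem 2.2:** *If $I$ and $J$ have the vanishing property, then the inclusion $\operatorname{adj}(IJ)\subseteq R$ factors through the multiplication map $\operatorname{adj}(I)\otimes_R\operatorname{adj}(J)\to R$. In particular, $\operatorname{adj}(IJ)\subseteq\operatorname{adj}(I)\operatorname{adj}(J)$.*

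*Proof:* Let $Y_1$ and $Y_2$ be principalizations of $I$ and $J$ on which the vanishing holds. Let $Y$ be a normalized blow-up of $\operatorname{Spec}R$ that dominates both. It is of finite type over $R$ (see [14, §1]). Put
$$C_1=\mathbf R\Gamma(Y_1,(I\mathcal O_{Y_1})^{-1}),\quad C_2=\mathbf R\Gamma(Y_2,(J\mathcal O_{Y_2})^{-1}),\quad C=\mathbf R\Gamma(Y,(IJ\mathcal O_Y)^{-1}).$$
These complexes are perfect, as $R$ is regular. Write $(-)^\vee=\mathbf R\!\operatorname{Hom}_R(-,R)$. Grothendieck duality and the hypothesis give
$$C_1^\vee\simeq\operatorname{adj}(I),\qquad C_2^\vee\simeq\operatorname{adj}(J),\qquad H^0(C^\vee)=H^0(Y,IJ\omega_Y).$$
Pulling back to $Y$ and taking the cup product gives a morphism $C_1\otimes^{\mathbf L}C_2\to C$. By perfectness its dual is a morphism $C^\vee\to C_1^\vee\otimes^{\mathbf L}C_2^\vee$. In degree zero we obtain
$$\operatorname{adj}(IJ)\subseteq H^0(Y,IJ\omega_Y)\longrightarrow\operatorname{adj}(I)\otimes_R\operatorname{adj}(J)\longrightarrow R.$$
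Over the generic point all three schemes equal $\operatorname{Spec}K$, and the cup product is the multiplication $K\otimes_KK\to K$. So the composite becomes the identity after tensoring with $K$, and therefore it is the inclusion. ∎

The next result is known; see Ajit [2, Proposition 4.1]. We include the short proof, which is the argument used by Ishii [10, §2] for finitely supported ideals.

**Proposition 2.3:** *In an excellent regular domain of dimension at most three, every non-zero ideal $I$ has the vanishing property.*

*Proof:* In such a ring every non-zero ideal has a principalization $Y$, by Cossart and Piltant [3, Proposition 4.4]. To prove the vanishing we may assume that $(R,\mathfrak m)$ is local. Let $I=(a_1,\dots,a_l)$. It suffices to treat the base change $Y'$ of $Y$ to the faithfully flat extension $R'=R[T_1,\dots,T_l]_{\mathfrak mR[T_1,\dots,T_l]}$.

Let $H\subset Y'$ be the zero scheme of the section $\sum T_ia_i$ of $I\mathcal O_{Y'}$. Since the $a_i$ generate $I\mathcal O_Y$, the scheme $H$ is a localization of a vector bundle over $Y$. So $H$ is empty, or it is regular, integral and birational onto its image in $\operatorname{Spec}R'$. That image has dimension at most two. Grauert–Riemenschneider vanishing for surfaces [13, Theorem 2.3], applied over the normalization of the image, gives $H^i(H,\omega_H)=0$ for $i>0$. Also $H^i(Y',\omega_{Y'})=0$ for $i>0$ by [14, (2.2.1)(c)]. The exact sequence $0\to\omega_{Y'}\to I\omega_{Y'}\to\omega_H\to0$ finishes the proof. ∎

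**Corollary 2.4:** *Adjoints are subadditive in every excellent regular domain of dimension at most three.* ∎

As in [9], a *generalized regular system of parameters* is a permutable regular sequence such that the quotient by any subset of it is a regular domain. In [9, Corollary 4.2] the two ideals are monomial in the same system. We remove this restriction.

**Corollary 2.5:** *Let $R$ be a regular domain. Let $I$ be generated by monomials in one generalized regular system of parameters, and $J$ by monomials in another. Then $\operatorname{adj}(IJ)\subseteq\operatorname{adj}(I)\operatorname{adj}(J)$.*

*Proof:* By Theorem 2.2 and symmetry, it suffices to show that $I$ has the vanishing property. Let $x_1,\dots,x_d$ be its system of parameters. Map $B=\mathbb Z[X_1,\dots,X_d]$ to $R$ by $X_i\mapsto x_i$, and write $I=I_0R$ with $I_0$ monomial. By [7], $I_0$ has a toric principalization $Y_0$ in which each center is the intersection of two toric divisors. The elements $x_1/x_2,x_2,\dots,x_d$ form a generalized regular system of parameters of $R[U]/(x_2U-x_1)$. By induction, $Y=Y_0\otimes_BR$ is a principalization of $I$, and $I\omega_Y$ is the pullback of $I_0\omega_{Y_0}$.

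Put $\phi(\rho)=\min\{\langle a,\rho\rangle\mid X^a\in I_0\}$. This function is concave, and it is linear on each cone of the fan of $Y_0$. Let $e\in\mathbb Z^d$ and $i>0$. The degree $e$ part of $H^i(Y_0,I_0\omega_{Y_0})$ is the $(i-1)$st reduced cohomology of the simplicial complex spanned by the rays $\rho$ of the fan with
$$\langle e+(1,\dots,1),\rho\rangle\le\phi(\rho)$$
(see [4, Theorem 9.1.3], whose Čech computation is valid over $\mathbb Z$). This complex is a deformation retract of the convex subset of the standard simplex defined by the same inequality. So it is empty or contractible, and $H^i(Y_0,I_0\omega_{Y_0})=0$.

For a monomial ideal $\mathfrak b$, the module $B/\mathfrak b$ has a finite filtration whose factors are quotients of $B$ by sets of variables. Hence $\operatorname{Tor}^B_j(B/\mathfrak b,R)=0$ for $j>0$. The terms of the toric Čech complex of $I_0\omega_{Y_0}$ are sums of directed unions of fractional monomial ideals, so they too have no higher Tor with $R$. It follows that $\mathbf R\Gamma(Y,I\omega_Y)\simeq H^0(Y_0,I_0\omega_{Y_0})\otimes^{\mathbf L}_BR$, which has no cohomology in positive degrees. ∎

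## 3. An inseparable hypersurface

In this section $(R,\mathfrak m)$ is a regular local ring of dimension $r+3$, with $r\ge0$, and of residue characteristic $p>0$. Let $z_1,\dots,z_r$ be part of a regular system of parameters, and let $S=R/(z_1,\dots,z_r)$. We use the same letter for an element of $R$ and its image in $S$.

Choose a non-zero non-unit $h\in S$ with $p\in hS$. Thus $h$ is arbitrary if $p=0$ in $S$, and otherwise we may take $h=p$. Choose a regular system of parameters $s,t,x$ of $S$ with
$$h\notin(s,x)S.$$
This is possible: the primes $x+t^j$ are pairwise non-associate, so one of them does not divide $h$ and can replace $x$, and then the same argument applies to the $s+t^j$ in $S/(x)$.

Let $\nu$ be the order of $h$ in $S/(x)$. Lift $s,t,x$ to $R$, and lift $h$ to an element
$$h=h_\nu(s,t)+ax,$$
where $a\in R$ and $h_\nu$ is a form of degree $\nu$ over $R$ with at least one unit coefficient.

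Let $q>\nu$ be a power of $p$, let $k=q+1$, and let $n>kq$ be a multiple of $q$. Put $\varepsilon=1/n$ and $c=1/q+\varepsilon$, so that $c<1/(q-1)\le 1/\nu$. Define
$$h'=h+s^q,\qquad x'=x-s^{k+1},\qquad f=x^q-s^{kq}h',\qquad W=shh'.$$
The characteristic enters only through the congruence
$$f\equiv x^q-s^{(k+1)q}\equiv x'^{\,q}\pmod{hS}.\tag{1}$$
For a prime divisor $v$ of $R$ or of $S$, put
$$D(v)=c\,v(f)+(1-kq\varepsilon)\,v(s)+(1-\varepsilon)\,v(h)+(1-\varepsilon)\,v(h').$$
The four coefficients lie in $\varepsilon\mathbb Z$ and strictly between $0$ and $1$.

**Proposition 3.1:** *Let $v$ be a prime divisor of $R$ with $v(fW)>0$. Put $b=\min\{v(s),v(t)\}$ and $\zeta=v(z_1\cdots z_r)$. Then*
$$v(W)+A_R(v)>D(v)+\zeta+2b+(\nu-1)\varepsilon b.$$

*Proof:* The assertion is equivalent to
$$A_R(v)+\varepsilon\, v(s^{kq}hh')>c\,v(f)+\zeta+2b+(\nu-1)\varepsilon b.\tag{2}$$

First suppose that $v(x)<kv(s)$. Then $v(f)=qv(x)$, and $A_R(v)\ge\zeta+2b+v(x)$ by (b). So it suffices to show that
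$$kq\,v(s)+v(hh')>q\,v(x)+(\nu-1)b.$$
If $v(x)\ge\nu b$, this holds because $v(h)\ge\nu b$. If $v(x)<\nu b$, the right side is less than $q(\nu+1)b\le kq\,v(s)$.

From now on suppose that $v(x)\ge kv(s)$. Put $u=x/s^k$ and $R_1=R[u]\cong R[U]/(s^kU-x)$. This ring is regular, since $R_1[1/s]$ and $R_1/(s)$ are, and $J_{R_1/R}=s^kR_1$. We have $f=s^{kq}f_1$ with
$$f_1=u^q-h'=u^q-h_\nu(s,t)-as^ku-s^q.$$
Write $A_1=A_{R_1}(v)=A_R(v)-kv(s)$. Then (2) becomes
$$A_1+\varepsilon\, v(hh')>c\,v(f_1)+\zeta+2b+(\nu-1)\varepsilon b,\tag{3}$$
and (b), applied in $R$, gives
$$A_1\ge\zeta+v(s)+v(t)+v(u).\tag{4}$$
The ring $R_1/(f_1)$ is finite over $R$, and $u$ is nilpotent in it modulo $\mathfrak m$. So $\mathfrak n=(s,t,u,z_1,\dots,z_r)$ is the only maximal ideal of $R_1$ that contains $f_1$. Hence, whenever $v(f_1)>0$, the valuation $v$ is a prime divisor of $(R_1)_{\mathfrak n}$, and we may apply Lemma 1.2 in that ring. Let $z_+$ be the list of those $z_i$ with $v(z_i)>0$.

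*The case $b>0$.* Here $v(h)\geq \nu b$ and $v(h')\ge\nu b$. So (3) follows once we prove
$$A_1\ge c\,v(f_1)+\zeta+2b-\varepsilon\nu b.\tag{5}$$
If $qv(u)<\nu b$, then $v(f_1)=qv(u)$. Thus $c\,v(f_1)\le v(u)+\varepsilon\nu b$, and (5) follows from (4).

If $qv(u)\ge\nu b$, then $v(f_1)\ge\nu b>0$. Give $s,t,u$ the weights $b,b,\nu b/q$, give each $z_i$ in $z_+$ the weight $v(z_i)$, and take $\beta=\nu b$. Since $k,q>\nu$, we have $f_1^*=Y_3^q-h_\nu(Y_1,Y_2)$. By (e) this has order at most $\nu$ at every prime. Lemma 1.2 and $c<1/\nu$ give
$$A_1\ge\zeta+2b+\frac{\nu b}{q}+c\,(v(f_1)-\nu b),$$
which is (5).

*The case $b=0$.* Suppose that $v(f_1)>0$. The image of $f_1$ in the regular local ring $(R_1)_{\mathfrak n}/(z_+)$ has order $\nu$. By the Zariski–Nagata theorem [18, (38.3)] it has order at most $\nu$ at every prime of that ring, and hence at every prime of a polynomial ring over it. Lemma 1.2, applied to $z_+$ with $\beta=0$, gives $A_1\ge\zeta+v(f_1)/\nu>\zeta+c\,v(f_1)$. This proves (3).

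Finally suppose that $v(f_1)=0$. As $v(fW)>0$, either $v(s)>0$ or $v(hh')>0$. In both cases (3) follows from (4). ∎

We next bound from above the ideal of $S$ that $D$ defines. Put
$$\mathfrak a=(s,x)S\cap(h',x)S\cap(h,x')S.$$

**Proposition 3.2:**

1. *The element $W$ lies in $\mathfrak a$ but not in $\mathfrak m\mathfrak a$.*
2. *There is a finite set $\mathcal V$ of prime divisors of $S$, all positive on $fW$, with the following property. Let $E$ be a product of non-negative powers of $f,s,h,h'$, and let $G\in S$ satisfy*
$$v(G)+A_S(v)>v(E)+D(v)\quad\text{for all }v\in\mathcal V.$$
*Then $G\in E\mathfrak a$.*

*Proof:* Clearly $W\in\mathfrak a$. In the factorial ring $S/(x)$, the prime $s$ divides neither $h$ nor $h'$. So an element of the image of $\mathfrak a$ has the form $sh'G$ and lies in $(h,s^{q+2})$. As $h'\equiv s^q$ modulo $h$, we get $s^{q+1}G\in(h,s^{q+2})$, whence $G\in(h,s)$. If $W$ were in $\mathfrak m\mathfrak a$, we would have $h\in\mathfrak m(h,s)$ in $S/(x)$, and so $s$ would divide $h$ there. This proves the first assertion.

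For the second, we put three kinds of valuations into $\mathcal V$. The first are the $\pi$-adic valuations for the prime factors $\pi$ of $fW$ in $S$. For these $A_S(v)=1$, so $v(G)\ge v(E)$. Thus $E$ divides $G$, and we may assume that $E=1$.

Next take the valuation that is monomial in $s,x$ with $v(s)=1$ and $v(x)=k$. Here $v(f)\ge kq$, so $D(v)\ge ckq+1-kq\varepsilon=k+1=A_S(v)$. Hence $v(G)>0$, that is, $G\in(s,x)$.

Lastly, let $(g,y)$ be either of the pairs $(h',x)$ and $(h,x')$. It is a regular sequence, because $y$ is a prime element of $(s,x)$ and $g\notin(s,x)$. The ideal $\mathfrak q=(g,y^q)$ contains $f$, by (1) in the case of the second pair. Its associated primes $P$ have height two. We put the Rees valuations of all the ideals $\mathfrak qS_P$ into $\mathcal V$. For each of them,
$$D(v)\ge c\,v(f)+(1-\varepsilon)v(g)\ge(1+1/q)\,v(\mathfrak q),\qquad v(y^{q-1})\ge(1-1/q)\,v(\mathfrak q).$$
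Therefore $v(Gy^{q-1})+A_S(v)>v(\mathfrak q^2)$.

In dimension two the Rees valuations of an ideal determine its adjoint [9, Corollary 5.4], so $Gy^{q-1}\in\operatorname{adj}(\mathfrak q^2S_P)$. As $\mathfrak q$ is generated by a regular sequence of length two, $\operatorname{adj}(\mathfrak q^2S_P)\subseteq\mathfrak qS_P$ by [14, (1.4.1)(ii)]. This holds for every $P$, so $Gy^{q-1}\in(g,y^q)$, and $G\in(g,y)$. ∎

**Remark:** Take $r=0$, and regard $D$ as a $\mathbb Q$-divisor. The two propositions say that the multiplier ideal of $D\cdot(s,t)^2$, defined by valuations as in Definition 0.1, is not contained in $\mathfrak m$ times that of $D$. So Corollary 2.4 does not extend to rational exponents.

## 4. Rings in which adjoints are subadditive

We now use the parameters $z_i$ to pass from $D$ to an ideal with exponent one. This device is suggested by Mustață's summation formula [17].

Write $g_1,\dots,g_4$ for $f,s,h,h'$, and $d_1,\dots,d_4$ for their coefficients in $D$. For an integer $M\ge1$ put
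$$F=\prod_{i=1}^4 g_i^{\,n(M-d_i)},\qquad E=F/(fW)^M.$$
Since $nd_i\le n-1$, the element $E$ is a product of non-negative powers of the $g_i$. For every prime divisor $v$ of $R$ or of $S$,
$$\varepsilon\, v(F)=M\,v(fW)-D(v),\qquad(1-\varepsilon)\,v(F)=v(E)+D(v).\tag{6}$$

**Theorem 4.1:** *Let $(R,\mathfrak m)$ be a regular local ring of dimension $r+3\ge4$ and of positive residue characteristic. With the notation above, let*
$$I=(F,z_1^{rn},\dots,z_r^{rn}),\qquad J=(s,t)^2.$$
*For all large $M$, the element $EW$ lies in $\operatorname{adj}(IJ)$ but not in $\mathfrak m\operatorname{adj}(I)$. In particular, $\operatorname{adj}(IJ)\not\subseteq\operatorname{adj}(I)\operatorname{adj}(J)$.*

*Proof:* Let $v$ be a prime divisor of $R$. If $v(fW)=0$, then $v(IJ)=0<A_R(v)$. Otherwise, bound $v(I)$ by a weighted average of the values of the generators. By (6),
$$v(I)\le(1-\varepsilon)v(F)+\frac{\varepsilon}{r}\sum_i v(z_i^{rn})=v(E)+D(v)+\zeta.$$
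Since $v(J)=2b$, Proposition 3.1 gives $v(EW)+A_R(v)>v(IJ)$. Thus $EW\in\operatorname{adj}(IJ)$.

Now let $v\in\mathcal V$ and $N=\varepsilon v(F)/r$. By (6), $N$ tends to infinity with $M$. The set $\mathcal V$ is finite and does not depend on $M$. So for large $M$, Lemma 1.3 applies to every such pair $v,N$ and to $g_1,\dots,g_4$. The resulting valuation satisfies $v_N(I)=v(F)$ and $A_R(v_N)=A_S(v)+\varepsilon v(F)$. If $G\in\operatorname{adj}(I)$, then its image $\bar G$ in $S$ satisfies
$$v(\bar G)+A_S(v)\ge v_N(G)+A_R(v_N)-\varepsilon v(F)>(1-\varepsilon)v(F)=v(E)+D(v).$$
By Proposition 3.2, $\operatorname{adj}(I)$ maps into $E\mathfrak a$, while $EW\notin\mathfrak mE\mathfrak a$. Hence $EW\notin\mathfrak m\operatorname{adj}(I)$.

The $(s,t)$-adic valuation shows that $\operatorname{adj}(J)\subseteq\mathfrak m$, which gives the last assertion. ∎

**Theorem 4.2:** *For an excellent regular local ring $R$ the following are equivalent:*

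1. *$\operatorname{adj}(IJ)\subseteq\operatorname{adj}(I)\operatorname{adj}(J)$ for all non-zero ideals $I,J$ of $R$.*
2. *Either $\dim R\le3$, or the residue field of $R$ has characteristic zero.*

*Proof:* The first condition implies the second by Theorem 4.1. If $\dim R\le3$, the first condition is Corollary 2.4. If $\mathbb Q\subseteq R$, then adjoints are the multiplier ideals with exponent one [14, (1.3.1)], and these are subadditive on excellent regular schemes over $\mathbb Q$ [12, Appendix A]. ∎

**Example:** Let $\Bbbk$ be a field of characteristic $p$ and $R=\Bbbk[s,t,x,z]_{(s,t,x,z)}$. The Gauss extensions satisfy the conclusions of Lemma 1.3 for every $N>0$, so $M=1$ is allowed. Take $h=t$, $q=p$ and $n=p(p+2)$. Then
$$f=x^p-s^{p(p+1)}(t+s^p),\qquad F=f^{\,p^2+p-3}\,s^{p(p+1)}\,t\,(t+s^p),$$
and $F/f$ violates subadditivity for $I=(F,z^{p(p+2)})$ and $J=(s,t)^2$. For $p=2$,
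$$I=\big(\,(x^2+s^6t+s^8)^3\,s^6\,t\,(t+s^2),\ z^8\,\big).$$
So it is not enough in Corollary 2.5 that one of the two ideals be monomial.

The term $(\nu-1)\varepsilon b$ in Proposition 3.1 has not been used so far. It yields the counterexamples to Lipman's conjectures.

**Theorem 4.3:** *Let $(S,\mathfrak m_S)$ be a three-dimensional regular local ring of positive residue characteristic, and let $R=S[z]_{(\mathfrak m_S,z)}$. Then $R$ has an ideal $L$ with three generators such that*
$$\operatorname{adj}(L^3)\ne L\operatorname{adj}(L^2).$$
*As $L$ has analytic spread at most three, Conjecture (1.6) of [14] is false.*

*Proof:* Choose $s,t,x,h$ in $S\subset R$ as in Section 3, with $\nu\ge2$. This inequality is automatic if $h\in\mathfrak m_S^2$. Otherwise extend $h$ to a regular system of parameters $h,s,t$ and put $x=h-t^2$. Take $M=1$ and
$$L=(F,\ sz^n,\ tz^n).$$

Let $v$ be a prime divisor of $R$. If $v(fW)=0$, then $v(L)=0$. Otherwise, by (6) and Proposition 3.1,
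$$\begin{aligned}3v(L)&\le(1-\varepsilon)v(F)+(2+\varepsilon)(b+nv(z))\\&=v(Ez^{2n})+D(v)+v(z)+(2+\varepsilon)b\\&<v(EWz^{2n})+A_R(v).\end{aligned}$$
So $EWz^{2n}\in\operatorname{adj}(L^3)$.

Let $G\in\operatorname{adj}(L^2)$, and expand $G=\sum G_jz^j$ in $S[[z]]$. For $v\in\mathcal V$, let $v_N$ be the Gauss extension with $v_N(z)=N=\varepsilon v(F)$. Then $v_N(L)=v(F)=nN$, and by (d),
$$v(G_n)+nN\ge v_N(G)>2v(F)-A_S(v)-N.$$
Thus $v(G_n)+A_S(v)>(1-\varepsilon)v(F)$, and $G_n\in E\mathfrak a$ by (6) and Proposition 3.2. Also $F=EfW\in\mathfrak m_SE\mathfrak a$. So the coefficient of $z^{2n}$ in any element of $L\operatorname{adj}(L^2)$ lies in $\mathfrak m_SE\mathfrak a$. Since $EW\notin\mathfrak m_SE\mathfrak a$, we conclude that $EWz^{2n}\notin L\operatorname{adj}(L^2)$. ∎

**Corollary 4.4:** *In Theorem 4.3 let $S=\Bbbk[s,t,x]_{(s,t,x)}$, with $\Bbbk$ algebraically closed of positive characteristic. Then $L$ has a principalization, and $H^1(Y,L\omega_Y)\ne0$ for every principalization $Y$ of $L$. Thus the vanishing conjecture (2.2) of [14] is false.*

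*Proof:* By embedded resolution of surfaces in smooth threefolds [5], there is a sequence of blow-ups of $\operatorname{Spec}S$ with regular centers after which the divisor of $Ft$ has simple normal crossings. After base change to $R$, the generators of $L$ are locally units times monomials in the components of the simple normal crossings divisor of $Ftz$. So $L$ has a principalization by [7].

On any principalization $Y$, the Koszul complex of the three generators gives an exact sequence
$$0\to\omega_Y\to(L\omega_Y)^{\oplus3}\to(L^2\omega_Y)^{\oplus3}\to L^3\omega_Y\to0,$$
as in [14, (2.3)]. We have $H^2(Y,\omega_Y)=0$ by [14, (2.2.1)(c)]. If $H^1(Y,L\omega_Y)$ were zero, the last map would be surjective on global sections. This would give $\operatorname{adj}(L^3)=L\operatorname{adj}(L^2)$, contrary to Theorem 4.3. ∎
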